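# K-theory away from the characteristic is an invariant of triangulated categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blumberg–Mandell and Cisinski proved that a weakly exact functor inducing an equivalence of homotopy categories induces an equivalence of K-theory spectra. We show that, away from the characteristic, no functor between the models is needed. The K-theory of a stable ∞-category with coefficients prime to its characteristic is a functor of its triangulated homotopy category. The same holds integrally for the homotopy K-theory of every stable ∞-category. We also show that when a functor between stable models is given, the exactness hypothesis is redundant outside a degenerate case.

## 1. Introduction

### Previous results

Call a Waldhausen category *good* if its weak equivalences satisfy two out of three and are closed under retracts, and every map factors as a cofibration followed by a weak equivalence. Blumberg and Mandell [BM, Theorem 1.3] and Cisinski [Ci], extending Thomason–Trobaugh [TT, 1.9.8], proved the following.

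> A weakly exact functor between good Waldhausen categories that induces an equivalence of homotopy categories induces an equivalence of K-theory spectra.

Thomason asked whether an equivalence of homotopy categories is enough by itself. Schlichting [Sc] showed that it is not. For $p\ge5$, the stable module categories of $\mathbb Z/p^2$ and $\mathbb F_p[\epsilon]/(\epsilon^2)$ are equivalent as triangulated categories but have different $K_4$. He deduced that no functor on triangulated categories both recovers Quillen's K-theory and satisfies localization.

The known positive results without a functor require special categories or extra structure.

- They hold for derived categories of rings (Dugger–Shipley [DS]), and whenever the enhancement is unique (see [CNS]). Uniqueness fails in general [Sc, RSV].
- They hold in the presence of a bounded t-structure (Neeman [Ne1] and Barwick [Ba]; Efimov [Ef] for homotopy K-theory).
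- For arbitrary stable ∞-categories, Raptis [Ra] recovers K-theory in degrees below $n$ from the homotopy $n$-category with its distinguished squares. For the ordinary homotopy category, this gives $K_0$.

### New results

Write $K$ for connective K-theory, $KH$ for Weibel's homotopy K-theory, and $K(-;\Lambda)$ for the smash product of $K$ with the Moore spectrum of $\Lambda$. We call $\Lambda$ *admissible* for an additive category $\mathcal T$ in either of these cases:

- **(a)** $\Lambda=\mathbb Z/\ell^\nu$, and the prime $\ell$ acts invertibly on all Hom groups of $\mathcal T$;
- **(b)** $\Lambda=\mathbb Z[1/p]$, and all Hom groups of $\mathcal T$ are $p$-primary torsion.

**Theorem A.** *There are functors $K^{\rm tri}$ and $KH^{\rm tri}$ from the $(2,1)$-category of small triangulated categories and triangle functors to spectra, and maps*
$$K(\mathcal C)\to K^{\rm tri}(h\mathcal C),\qquad KH(\mathcal C)\to KH^{\rm tri}(h\mathcal C),$$
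*natural in the small stable ∞-category $\mathcal C$, with the following properties.*

1. *The first map is an equivalence with coefficients in any $\Lambda$ admissible for $h\mathcal C$.*
2. *The second map is always an equivalence.*

In particular, the triangulated category $h\mathcal C$ determines $K(\mathcal C)[1/p]$ in characteristic $p$, all mod $n$ K-groups in characteristic zero, and $KH(\mathcal C)$ in every case. Schlichting's example shows that $p$ must be inverted in characteristic $p$. Part (2) uses the main theorem of the preprint [Ef]; part (1) does not.

For a good Waldhausen category $\mathcal W$, let $SW(\mathcal W)$ be the Spanier–Whitehead category. It is obtained from $\mathrm{Ho}\,\mathcal W$ by inverting suspension, and is triangulated by the Puppe sequences. We write $KH(\mathcal W)$ for the homotopy K-theory of its canonical enhancement (see §6).

**Corollary B.** *Let $\mathcal W,\mathcal W'$ be good Waldhausen categories with $SW(\mathcal W)\simeq SW(\mathcal W')$ as triangulated categories. Then $KH(\mathcal W)\simeq KH(\mathcal W')$, and $K(\mathcal W;\Lambda)\simeq K(\mathcal W';\Lambda)$ for every $\Lambda$ admissible for $SW(\mathcal W)$.*

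The hypothesis holds as soon as some abstract equivalence $\mathrm{Ho}\,\mathcal W\simeq \mathrm{Ho}\,\mathcal W'$ respects suspension and Puppe sequences.

**Corollary C.**

1. *Let $\mathcal T$ be the homotopy category of a small stable ∞-category, and let $\mathcal S\subset\mathcal T$ be thick. Then $KH^{\rm tri}$ sends $\mathcal S\to\mathcal T\to\mathcal T/\mathcal S$ to a cofibre sequence. So does $K^{\rm tri}(-;\Lambda)$ if $\Lambda$ is admissible for $\mathcal T$.*
2. *For noetherian schemes $X,Y$, every triangle functor $D^b(\mathrm{coh}\,X)\to D^b(\mathrm{coh}\,Y)$ induces a map of integral G-theory spectra. These maps respect composition, and agree with the usual maps for functors that lift to the enhancements.*

Part (2) applies, for example, to the non-Fourier–Mukai functors of [RVN].

Our second theorem keeps the functor and the integral conclusion, but removes exactness. A morphism $f$ is *regular* if $f=fgf$ for some $g$. An object of the idempotent completion of $\mathcal T$ is *split* if every morphism out of it is regular.

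**Theorem D.** *Let $F\colon\mathcal C\to\mathcal C'$ be any functor between stable ∞-categories such that $hF$ is an equivalence of ordinary categories. Extend $F$ to idempotent completions. Then $F$ is an equivalence if and only if the canonical map $\Sigma FX\to F\Sigma X$ is invertible for every split object $X$.*

*In particular, if $0$ is the only split object, then $F$ is an equivalence and $K(\mathcal C)\simeq K(\mathcal C')$.*

There are no nonzero split objects among finite spectra, or in $\mathrm{Perf}(R)$ for a domain $R$ that is not a division ring. The condition on split objects cannot be dropped. Both facts are checked in §7.

### Method

A known Auslander-type resolution expresses $K(\mathcal C)$ through the abelian category $\mathrm{mod}\,h\mathcal C$ and the additive ∞-category underlying $\mathcal C$; see [Ne2, Kl, RSW]. With admissible coefficients, the K-theory of each term depends only on $h\mathcal C$. The difficulty is the map between them.

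That map is governed by a natural transformation $\theta$ which depends on the enhancement. However, the value of $\theta$ on each module is the $\mathrm{Ext}^3$ class by which Heller [He] encodes the triangulation. We build a category from these individual classes. An $\mathbb A^1$-homotopy then shows that the way they are assembled into $\theta$ does not matter.

## 2. Conventions and quoted results

Grading is homological, and $\hom$ denotes a mapping spectrum. The stable subcategory *generated* by some objects is their closure under shifts, cofibres and equivalences; retracts are not added. We write $\mathbb K$ for nonconnective K-theory.

Put $\mathbb S[x]=\Sigma^\infty_+\mathbb N$. For a small stable ∞-category $\mathcal B$, let $\mathcal B[x]=\mathcal B\otimes\mathrm{Perf}(\mathbb S[x])$, using the idempotent complete tensor product.

The simplicial ring $\mathbb Z[\Delta^\bullet]$ lifts to a simplicial ring spectrum with $\mathbb S[\Delta^n]=\mathbb S[x_1,\dots,x_n]$. Indeed, in the coordinates $x_i=t_0+\dots+t_{i-1}$, all structure maps send variables to variables, $0$ or $1$. As in [Ef], set
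$$KH(\mathcal B)=\big|\mathbb K(\mathcal B\otimes\mathrm{Perf}(\mathbb S[\Delta^\bullet]))\big|.$$
For rings and dg categories this is the usual definition [We]. The functors $K$, $\mathbb K$ and $KH$ preserve filtered colimits, and the last two are invariant under idempotent completion.

We use the following results.

**(F1) Localization** [BGT, HLS]. For a thick subcategory $\mathcal B\subset\mathcal P$, both $K$ and $KH$ send $\mathcal B\to\mathcal P\to\mathcal P/\mathcal B$ to a cofibre sequence.

**(F2) Derived categories** [BCKW, Kl]. Let $\mathcal A$ be a small abelian category and $\mathcal B$ a stable ∞-category. Restriction identifies the ∞-category of exact functors $D^b(\mathcal A)\to\mathcal B$ with that of functors $\mathcal A\to\mathcal B$ that preserve zero objects and send short exact sequences to cofibre sequences.

**(F3) Theorem of the heart.** If $\mathcal B$ has a bounded t-structure with heart $\mathcal A$, then $D^b(\mathcal A)\to\mathcal B$ induces an equivalence on $K$ [Ba, Theorem 6.1] and on $KH$ [Ef].

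**(F4) Homotopy invariance.** We always have $KH(\mathcal B)\simeq KH(\mathcal B[x])$. Suppose that $\mathcal B$ comes from a dg category over a commutative ring $k$. Then $\mathbb K(\mathcal B;\Lambda)\simeq\mathbb K(\mathcal B[x];\Lambda)$ if $\Lambda=\mathbb Z/\ell^\nu$ with $\ell$ invertible in $k$, or if $\Lambda=\mathbb Z[1/p]$ with $p$ nilpotent in $k$ [Ta, Theorem 1.2].

**(F5) Cofinality and the plus construction** [BGT, §9], [LT, Lemma 2.4]. The map $K_i(\mathcal B)\to\mathbb K_i(\mathcal B)$ is injective for $i=0$ and bijective for $i>0$. For a connective ring spectrum $R$, the map $\mathbb K_i(R)\to\mathbb K_i(\pi_0R)$ is bijective for $i\le0$. There is also a natural homology isomorphism $BGL(R)\to\Omega^\infty\tau_{\ge1}\mathbb K(R)$.

Call an abelian group *$\Lambda$-acyclic* if it is a $\mathbb Z[1/\ell]$-module in case (a), or $p$-primary torsion in case (b). A spectrum vanishes with coefficients in $\Lambda$ exactly when all its homotopy groups are $\Lambda$-acyclic.

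## 3. The functors $K^{\rm tri}$ and $KH^{\rm tri}$

Let $\mathcal T$ be a small triangulated category. No enhancement is assumed in this section.

Let $\mathcal A=\mathrm{mod}\,\mathcal T$ be the category of finitely presented additive functors $\mathcal T^{op}\to\mathrm{Ab}$, and let $y\colon\mathcal T\to\mathcal A$ be the Yoneda embedding. Since $\mathcal T$ has weak kernels, $\mathcal A$ is closed under kernels, cokernels and extensions among all additive functors [Fr]. The objects $yX$ are projective.

Let $\mathcal D=D^b(\mathcal A)$, viewed as a stable ∞-category. Let $P(\mathcal T)\subset\mathcal D$ be generated by the objects $yX$. It is the stable ∞-category of bounded complexes in $\mathcal T$.

Define an exact autoequivalence $\sigma$ of $\mathcal A$ by $(\sigma M)(W)=M(\Sigma W)$, so that $\sigma yX\cong y\Sigma^{-1}X$. Put
$$G=\sigma[3]\colon\mathcal D\to\mathcal D.$$

Let $\mathcal L$ be the ∞-category of pairs $(U,\ t\colon U\to GU)$. Formally, it is the lax equalizer of $\mathrm{id}$ and $G$ [NS, II.1.4–5]. It is stable, with mapping spectra
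$$\hom\big((U,t),(V,u)\big)=\mathrm{fib}\Big(\hom(U,V)\xrightarrow{\ f\mapsto uf-G(f)t\ }\hom(U,GV)\Big).\tag{1}$$
There are exact functors
$$\pi,\chi\colon\mathcal L\to\mathcal D,\qquad \pi(U,t)=U,\qquad\chi(U,t)=\mathrm{fib}(t).$$
The functor $\pi$ is conservative, so it detects cofibre sequences.

Suppose $Q\in\mathcal D$ has homology only in degrees $0$ and $2$, and let $\alpha\colon\sigma H_0Q\to H_2Q$ be an isomorphism. The truncation cofibre sequence
$$Q\to H_0Q\to (H_2Q)[3]\overset{\alpha^{-1}}{\simeq}G(H_0Q)$$
defines an object $\kappa(Q,\alpha)\in\mathcal L$. This construction is functorial in $(Q,\alpha)$, and there are natural equivalences
$$\pi\kappa(Q,\alpha)\simeq H_0Q,\qquad\chi\kappa(Q,\alpha)\simeq Q.\tag{2}$$

Now let $\xi=(X\xrightarrow fY\xrightarrow gZ\xrightarrow\delta\Sigma X)$ be a distinguished triangle. Put
$$M_\xi=\mathrm{coker}(yg),\qquad Q_\xi=(yX\to yY\to yZ),$$
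with the complex in degrees $2,1,0$. Its homology is $H_0=M_\xi$, $H_1=0$ and $H_2=\ker(yf)$. The exact sequence
$$\mathcal T(\Sigma W,Y)\to\mathcal T(\Sigma W,Z)\xrightarrow{\delta}\mathcal T(\Sigma W,\Sigma X)\cong\mathcal T(W,X)\to\mathcal T(W,Y)$$
gives an isomorphism $\alpha_\xi\colon\sigma M_\xi\to H_2Q_\xi$, natural for morphisms of triangles. Set $n_\xi=\kappa(Q_\xi,\alpha_\xi)$.

**Definition.** Let $N(\mathcal T)\subset\mathcal L$ be the stable subcategory generated by all the $n_\xi$. By (2), $\chi$ maps $N(\mathcal T)$ into $P(\mathcal T)$. For $E=K$ or $KH$, define
$$E^{\rm tri}(\mathcal T)=\mathrm{cofib}\Big(E(N(\mathcal T))\xrightarrow{\ \chi\ }E(P(\mathcal T))\Big).$$

For example, $\pi_0K^{\rm tri}(\mathcal T)$ is the split Grothendieck group modulo the classes $[X]-[Y]+[Z]$. This is the usual group $K_0(\mathcal T)$.

A triangle functor $\Phi\colon\mathcal T\to\mathcal T'$ extends canonically to an exact functor $\Phi_!\colon\mathrm{mod}\,\mathcal T\to\mathrm{mod}\,\mathcal T'$ [Fr]. The isomorphism $\Phi\Sigma\cong\Sigma\Phi$ induces $\Phi_!\sigma\cong\sigma\Phi_!$. Thus $(\mathcal A,\sigma)$, and hence $\mathcal D,\mathcal L,\pi,\chi$, are functorial in $\mathcal T$. Since $\Phi_!$ is t-exact, it commutes with $\kappa$ and sends $n_\xi$ to $n_{\Phi\xi}$. Therefore $E^{\rm tri}$ is a functor.

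## 4. Resolving a stable ∞-category

In §§4–5, let $\mathcal C$ be a small stable ∞-category and put $\mathcal T=h\mathcal C$. Write $\mathcal C^\oplus$ for $\mathcal C$ regarded only as an additive ∞-category.

Let $\mathcal M$ be the ∞-category of functors $\mathcal C^{op}\to\mathrm{Sp}$ that preserve finite products. It has a pointwise t-structure whose heart consists of the additive functors $\mathcal T^{op}\to\mathrm{Ab}$. The objects
$$h_X=\tau_{\ge0}\hom_{\mathcal C}(-,X)$$
are compact generators of $\mathcal M$, and $\hom(h_X,V)\simeq V(X)$.

Let $P(\mathcal C^\oplus)\subset\mathcal M$ be generated by the $h_X$. It is the universal stable ∞-category receiving an additive functor from $\mathcal C^\oplus$ [Kl]. So there are exact functors, natural in $\mathcal C$,
$$q\colon P(\mathcal C^\oplus)\to\mathcal C,\quad h_X\mapsto X,\qquad\qquad w\colon P(\mathcal C^\oplus)\to P(\mathcal T),\quad h_X\mapsto yX.$$

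Let $\xi=(X\to Y\to Z)$ be a cofibre sequence in $\mathcal C$, that is, a pushout square with one corner zero. We also write $\xi$ for its distinguished triangle. The long exact homotopy sequence shows that the total cofibre of the square $h_\xi$ lies in the heart. More precisely,
$$\mathrm{cofib}\big(h_Y/h_X\to h_Z\big)\simeq M_\xi,\tag{3}$$
naturally in $\xi$. Every $M\in\mathcal A$ has this form: lift a presentation of $M$ to a map $Y\to Z$ in $\mathcal C$ and take its fibre. Hence $\mathcal A\subset P(\mathcal C^\oplus)$. By (F2), this inclusion extends to an exact functor
$$\rho\colon\mathcal D\to P(\mathcal C^\oplus).$$

The Verdier sequence in the next proof is known [Kl, RSW]. We recall the argument.

**Lemma 1.** *For $E=K$ or $KH$, there is a cofibre sequence, natural in $\mathcal C$,*
$$E(\mathcal D)\xrightarrow{\rho}E(P(\mathcal C^\oplus))\xrightarrow{q}E(\mathcal C).$$

*Proof.* Let $\mathcal E\subset\mathcal M$ consist of the objects with finitely many nonzero homotopy functors, all lying in $\mathcal A$. It is generated by $\mathcal A$, is thick in $P(\mathcal C^\oplus)$, and has a bounded t-structure with heart $\mathcal A$.

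By (3), $\hom(M_\xi,V)$ is the total fibre of $V(\xi)$. So the right orthogonal of $\mathcal E$ in $\mathcal M=\mathrm{Ind}\,P(\mathcal C^\oplus)$ consists of the exact functors $\mathcal C^{op}\to\mathrm{Sp}$. This gives
$$\mathrm{Ind}\big(P(\mathcal C^\oplus)/\mathcal E\big)\simeq\mathrm{Ind}\,\mathcal C.$$
By Yoneda, the localization sends $h_X$ to $X$. Hence $q$ induces a fully faithful and essentially surjective functor $P(\mathcal C^\oplus)/\mathcal E\to\mathcal C$. Now apply (F1) and (F3).

For naturality, let $F\colon\mathcal C\to\mathcal C'$ be exact. By (3), the functor $P(F)$ sends $M_\xi$ to $M_{F\xi}$, and so restricts to $(hF)_!$ on $\mathcal A$. ∎

**Lemma 2.** *The functor $w$ induces an equivalence on $KH$, and on $K(-;\Lambda)$ for admissible $\Lambda$.*

*Proof.* Restricting to finite sets of generators writes $w$ as a filtered colimit of functors. After idempotent completion, these have the form
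$$\mathrm{Perf}(R)\to\mathrm{Perf}(\pi_0R),\qquad R=\tau_{\ge0}\hom_{\mathcal C}(X,X).$$
By (F5), $\mathbb K_0(w)$ is bijective, so $K_0(w)$ is injective. It is also surjective, since $w$ hits the generators.

For $K(-;\Lambda)$, it therefore suffices to treat the map $\tau_{\ge1}\mathbb K(R)\to\tau_{\ge1}\mathbb K(\pi_0R)$. The fibre of $BGL_r(R)\to BGL_r(\pi_0R)$ is simply connected. Its homotopy groups are finite sums of the groups $\pi_iR=\mathcal T(\Sigma^iX,X)$ with $i\ge1$. These are $\Lambda$-acyclic, so the fibre has trivial reduced homology with coefficients in $\Lambda$.

By the Serre spectral sequence and (F5), the map
$$\Omega^\infty\tau_{\ge1}\mathbb K(R)\to\Omega^\infty\tau_{\ge1}\mathbb K(\pi_0R)$$
is an isomorphism on $H_*(-;\Lambda)$. Both sides are connected infinite loop spaces. So the map is an equivalence after $\ell$-completion in case (a), and after inverting $p$ in case (b). This proves the claim for $K(-;\Lambda)$.

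For $KH$ we follow the argument of [LT, Proposition 3.14], which is stated there for $\mathbb Z$-algebras. Put $R_n=R\otimes\mathbb S[\Delta^n]$, so that $\pi_*R_n=(\pi_*R)[x_1,\dots,x_n]$. The functor $\Omega^\infty$ preserves geometric realizations of connective spectra. By (F5), it is therefore enough to show that
$$|BGL_r(R_\bullet)|\to|BGL_r(\pi_0R_\bullet)|$$
is an equivalence for all $r$.

The spaces $BGL_r(\pi_0R_n)$ are connected, so the fibre of this map is $B|U_\bullet|$, where $U_n$ is the identity component of $GL_r(R_n)$. Subtracting the identity matrix gives
$$|U_\bullet|\simeq\Omega^\infty\big(\tau_{\ge1}R\otimes|\mathbb S[\Delta^\bullet]|\big)^{r^2}.$$
The ring spectrum $|\mathbb S[\Delta^\bullet]|$ has $\pi_0=\mathrm{coker}(\mathrm{ev}_1-\mathrm{ev}_0\colon\mathbb Z[x]\to\mathbb Z)=0$. It is therefore zero, and the fibre is contractible. ∎

## 5. Eliminating the enhancement

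We first show that the enhancement gives a section of $\pi\colon N(\mathcal T)\to\mathcal D$.

**Proposition 3.** *There is an exact functor $s\colon\mathcal D\to N(\mathcal T)$, with equivalences*
$$\pi s\simeq\mathrm{id},\qquad\chi s\simeq w\rho,$$
*all natural in $\mathcal C$. Moreover, $s(M_\xi)\simeq n_\xi$ for every distinguished triangle $\xi$.*

*Proof.* Let $\xi$ be a cofibre sequence. The functor $w$ sends the square $h_\xi$ to the commutative square $y\xi$ in the ordinary category $\mathcal A$. The total cofibre of that square in $\mathcal D$ is $Q_\xi$. So (3) gives an equivalence
$$wM_\xi\simeq Q_\xi,\tag{4}$$
natural in the cofibre sequence $\xi$.

Given $M\in\mathcal A$, choose $\xi$ and an isomorphism $M\cong M_\xi$. By (4), $wM$ has homology only in degrees $0$ and $2$. Together with $\alpha_\xi$, the equivalence (4) also gives isomorphisms
$$\beta_M\colon H_0(wM)\to M,\qquad\alpha_M\colon\sigma H_0(wM)\to H_2(wM).$$

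We claim that these are independent of choices and natural in $M$. Let $u\colon M_\xi\to M_{\xi'}$ be any map. By projectivity, it lifts to a commutative square in $\mathcal T$ from $Y\to Z$ to $Y'\to Z'$. Choosing a homotopy lifts this square to $\mathcal C$. Taking fibres then gives a map of cofibre sequences $\xi\to\xi'$.

This map induces $u$ under (3), because $yZ\to M_\xi$ is an epimorphism. It also induces a morphism of distinguished triangles. Naturality of (4) and of $\alpha_\xi$ now shows that $\alpha$ and $\beta$ commute with $u$. Applying this to the comparison isomorphism between two presentations of $M$ proves independence of choices.

Since $\alpha$ and $\beta$ relate functors with values in the ordinary category $\mathcal A$, no higher coherences are required. We obtain a functor
$$s_0\colon\mathcal A\to\mathcal L,\qquad s_0(M)=\kappa(wM,\alpha_M),$$
with $s_0(M_\xi)\simeq n_\xi$. This formula holds for all distinguished triangles, since each is isomorphic to one coming from a cofibre sequence.

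By (2) and $\beta$, the functor $\pi s_0$ is the inclusion $\mathcal A\to\mathcal D$, and $\chi s_0\simeq w|_{\mathcal A}$. As $\pi$ detects zero objects and cofibre sequences, (F2) applies to $s_0$. It extends $s_0$ and both equivalences to $\mathcal D$. The extension $s$ lands in $N(\mathcal T)$, because $\mathcal A$ generates $\mathcal D$.

Finally, $w$, $\kappa$ and the extension in (F2) are natural for exact functors $F\colon\mathcal C\to\mathcal C'$. Compatibility with $\alpha$ and $\beta$ amounts to equalities of maps in an ordinary category. These follow by using $F\xi$ to present $(hF)_!M_\xi$. ∎

**Proposition 4.** *The functor $s$ induces an equivalence on $KH$, and on $K(-;\Lambda)$ for admissible $\Lambda$.*

*Proof.* Let $E$ denote either theory, and put $\mathcal N=N(\mathcal T)$. Since $\pi s\simeq\mathrm{id}$, it suffices to prove $E(s\pi)\simeq\mathrm{id}$.

Write $s(U)=(U,\theta_U)$, where $\theta\colon\mathrm{id}_{\mathcal D}\to G$ is a natural transformation. By Proposition 3, the objects $s(U)$ generate $\mathcal N$.

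*Step 1: a model for $\mathcal N[x]$.* Let $i\colon\mathcal D\to\mathcal D[x]$ be extension of scalars. Then
$$\hom(iU,iV)\simeq\hom(U,V)\otimes\mathbb S[x],$$
and multiplication by $x$ is a natural endomorphism of $i$. Since $\mathcal D$ is idempotent complete, there are evaluation functors $\mathrm{ev}_a\colon\mathcal D[x]\to\mathcal D$ for $a=0,1$. They satisfy $\mathrm{ev}_ai\simeq\mathrm{id}$ and send $x$ to $a$.

Let $\mathcal L'$ be the lax equalizer of $\mathrm{id}$ and $G\otimes\mathrm{id}$ on $\mathcal D[x]$. The functors $i$ and $\mathrm{ev}_a$ commute with $G$. So they induce functors $i\colon\mathcal L\to\mathcal L'$ and $\mathrm{ev}_a\colon\mathcal L'\to\mathcal L$.

Let $\mathcal N'\subset\mathcal L'$ be generated by $i(\mathcal N)$. We then have
$$i\colon\mathcal N\to\mathcal N',\qquad\mathrm{ev}_0,\mathrm{ev}_1\colon\mathcal N'\to\mathcal N,\qquad\mathrm{ev}_ai\simeq\mathrm{id}.$$
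The canonical functor $\mathcal N[x]\to\mathcal L'$ is fully faithful. This can be checked on generators, where it follows from (1) because $-\otimes\mathbb S[x]$ preserves fibres. Thus $\mathcal N[x]$ is the idempotent completion of $\mathcal N'$.

*Step 2: the map $E(i)\colon E(\mathcal N)\to E(\mathcal N')$ is an equivalence.* For $KH$, this follows at once from (F4).

For $K(-;\Lambda)$ we use a dg model of $\mathcal L$. Its objects are pairs $(V,t)$, where $V$ is a bounded below complex of projectives in $\mathcal A$ with bounded homology, and $t\colon V\to\sigma V[3]$ is a chain map. Its Hom complexes are the shifted mapping cones representing (1).

In case (a), this dg category is $\mathbb Z[1/\ell]$-linear, so (F4) applies to $\mathcal N$.

In case (b), represent $n_\xi$ using the resolution
$$\cdots\to y\Sigma^{-1}Y\to y\Sigma^{-1}Z\to yX\to yY\to yZ$$
of $M_\xi$. Given finitely many triangles, a single power $p^m$ kills the identities of their vertices, and hence every term of these resolutions. The full dg subcategory on the corresponding objects $n_\xi$ is therefore $\mathbb Z/p^m$-linear. So $\mathcal N$ is a filtered union of stable subcategories to which (F4) applies.

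In both cases, $\mathbb K(\mathcal N;\Lambda)\simeq\mathbb K(\mathcal N[x];\Lambda)$. By (F5), the split injections $K_j(\mathcal N)\to K_j(\mathcal N')$ therefore have $\Lambda$-acyclic cokernels for $j\ge1$. For $j=0$ the cokernel is zero, since $i(\mathcal N)$ generates $\mathcal N'$. This proves the claim.

Both evaluations are retractions of $i$, so
$$E(\mathrm{ev}_0)\simeq E(\mathrm{ev}_1).\tag{5}$$

*Step 3: the homotopy.* Define $H\colon\mathcal L\to\mathcal L'$ by
$$H(U,t)=\big(iU,\ \ x\cdot i(t)+(1-x)\cdot i(\theta_U)\big).$$
Precisely, $i(t)$ and $i(\theta_U)$ are the components of two natural transformations $i\pi\to iG\pi$. We form the displayed combination in the mapping spectrum between these functors. By the universal property of the lax equalizer, this defines $H$. The functor $H$ is exact because $i\pi$ is exact. Evaluation gives
$$\mathrm{ev}_1H\simeq\mathrm{id},\qquad\mathrm{ev}_0H\simeq s\pi.$$

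If $t=\theta_U$, the structure map of $H(U,t)$ is homotopic to $i(\theta_U)$. Thus $H(sU)\simeq i(sU)$ lies in $\mathcal N'$. Since the objects $sU$ generate $\mathcal N$, it follows that $H$ restricts to a functor $\mathcal N\to\mathcal N'$. Now (5) gives
$$E(s\pi)\simeq E(\mathrm{ev}_0)E(H)\simeq E(\mathrm{ev}_1)E(H)\simeq\mathrm{id}.\qquad∎$$

## 6. Proofs of Theorem A and its corollaries

**Proof of Theorem A.** Proposition 3 gives a commutative square, natural in $\mathcal C$:
$$\begin{array}{ccc}
\mathcal D&\xrightarrow{\ \rho\ }&P(\mathcal C^\oplus)\\
{\scriptstyle s}\big\downarrow&&\big\downarrow{\scriptstyle w}\\
N(\mathcal T)&\xrightarrow{\ \chi\ }&P(\mathcal T).
\end{array}$$
Apply $E=K$ or $KH$ and take horizontal cofibres. The upper cofibre is $E(\mathcal C)$ by Lemma 1. The lower one is $E^{\rm tri}(\mathcal T)$ by definition. This defines the natural map $E(\mathcal C)\to E^{\rm tri}(h\mathcal C)$.

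By Lemma 2 and Proposition 4, both vertical functors induce equivalences on $KH$, and on $K(-;\Lambda)$ for admissible $\Lambda$. The same therefore holds for the map of cofibres. ∎

**Proof of Corollary B.** Let $L\mathcal W$ be the ∞-categorical localization of $\mathcal W$. It is pointed and has finite colimits, and $K(\mathcal W)\simeq K(L\mathcal W)$ by [BGT, §7]. The saturation hypothesis needed there holds by [BM, Theorem 6.4].

The ∞-category
$$\mathrm{St}(\mathcal W)=\mathrm{colim}\big(L\mathcal W\xrightarrow{\Sigma}L\mathcal W\xrightarrow{\Sigma}\cdots\big)$$
is stable, with triangulated homotopy category $SW(\mathcal W)$. This is the enhancement used to define $KH(\mathcal W)$. By additivity, $\Sigma$ acts as $-1$ on K-theory. Hence $K(\mathcal W)\simeq K(\mathrm{St}(\mathcal W))$, and Theorem A applies. ∎

**Proof of Corollary C.** For (1), write $\mathcal T=h\mathcal C$. Then $\mathcal S=h\mathcal B$ for a thick subcategory $\mathcal B\subset\mathcal C$, and $\mathcal T/\mathcal S=h(\mathcal C/\mathcal B)$. Admissibility passes to subcategories and to Verdier quotients. The claim follows from (F1) and the naturality in Theorem A.

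For (2), we have $G(X)\simeq KH(D^b(\mathrm{coh}\,X))$. This is because $K$ and $KH$ agree for stable ∞-categories with a bounded t-structure whose heart is noetherian; see the introduction of [Ef]. Now apply Theorem A(2). ∎

## 7. Automatic exactness

**Proof of Theorem D.** Necessity is clear. For sufficiency, we may assume that both categories are idempotent complete. Indeed, idempotent completion of stable ∞-categories commutes with passage to homotopy categories, and $F$ is already essentially surjective.

The functor $F$ preserves zero objects, so there is a natural map $a_X\colon\Sigma FX\to F\Sigma X$. All equations below hold in homotopy categories. There, $F$, $\Sigma F$ and $F\Sigma$ are additive equivalences.

*Step 1: if $f\colon X\to Y$ satisfies $(F\Sigma f)\,a_X=0$, then $f$ is regular.* Form the cofibre sequences
$$X\xrightarrow fY\xrightarrow gZ\xrightarrow\delta\Sigma X,\qquad FX\xrightarrow{Ff}FY\xrightarrow{g'}Z'\xrightarrow{\delta'}\Sigma FX.$$
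Apply $F$ to the two pushout squares defining the first sequence. The universal property of the pushouts defining the second gives a map $b\colon Z'\to FZ$ with
$$bg'=Fg,\qquad(F\delta)\,b=a_X\delta'.$$

Since $hF$ is an equivalence, each of $Fg$, $F\delta$, $F\Sigma f$ is a weak cokernel of the map before it. We use this four times.

- Since $g'\,Ff=0$, we have $g'=b'\,Fg$ for some $b'$.
- Since $\delta'b'\,Fg=0$, we have $\delta'b'=r\,F\delta$ for some $r$.
- Since $(1-bb')\,Fg=0$, we have $1-bb'=u\,F\delta$ for some $u$.
- These identities give
$$\big(1-a_Xr-(F\delta)u\big)F\delta=F\delta-(F\delta)bb'-(F\delta)(1-bb')=0.$$
Hence $1=a_Xr+(F\delta)u+v\,F\Sigma f$ for some $v$.

Compose the last identity on the left with $F\Sigma f$. The first two terms vanish, leaving $F\Sigma f=(F\Sigma f)\,v\,(F\Sigma f)$. So $f$ is regular.

*Step 2: if $a_X=0$, then $X=0$.* By Step 1, such an $X$ is split. The hypothesis then says that $a_X$ is invertible, so $X=0$.

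*Step 3: every $a_X$ is invertible.* Up to isomorphism, the map from $F\Sigma X$ to the cofibre of $a_X$ has the form $F\Sigma f$ for some $f\colon X\to Y$. By Step 1, $f=ff'f$ for some $f'$.

Split the idempotent $f'f$ as $X\xrightarrow eX_0\xrightarrow jX$, with $ej=1$. Then $e=ef'f$, so naturality gives
$$a_{X_0}=(F\Sigma e)\,a_X\,(\Sigma Fj)=0.$$
By Step 2, $X_0=0$. Hence $f=0$, and $a_X$ is a split epimorphism.

The map from the fibre of $a_X$ to $\Sigma FX$ is therefore a split monomorphism. Write it as $\Sigma Fk$ for a split monomorphism $k\colon X_1\to X$. Then
$$(F\Sigma k)\,a_{X_1}=a_X\,(\Sigma Fk)=0,$$
so $a_{X_1}=0$. By Step 2, $X_1=0$, and $a_X$ is invertible.

*Conclusion.* The functor $F$ preserves zero objects and suspension, so it is exact [Lu, Corollary 1.4.2.14]. It is then fully faithful, because $\pi_n\hom(X,Y)=h\mathcal C(\Sigma^nX,Y)$. ∎

**Waldhausen categories.** Let $\mathcal W,\mathcal W'$ be good, with $L\mathcal W$ and $L\mathcal W'$ stable, and suppose that $\mathrm{Ho}\,\mathcal W$ has no nonzero split object. Let $F\colon\mathcal W\to\mathcal W'$ preserve weak equivalences and induce an equivalence of homotopy categories. By Theorem D, $F$ is a Dwyer–Kan equivalence. It is therefore weakly exact [BM, Corollary 6.3], and induces an equivalence on integral K-theory. In this setting, both the exactness hypothesis of [BM, Theorem 1.3] and the undercategory hypothesis of [BM, Theorem 1.4] are redundant.

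**Categories without split objects.** Let $R$ be a ring spectrum such that $\pi_0R$ has no idempotents other than $0$ and $1$, and is not a division ring. Then $\mathrm{Perf}(R)$ has no nonzero split object.

To see this, suppose $X\neq0$ is split, and choose a nonzero map $f\colon X\to\Sigma^nR$. Write $f=fgf$. The idempotent $fg$ is nonzero, so it equals $1$. Thus $\Sigma^nR$ is a summand of $X$, and is itself split. Every element of $\pi_0R$ is then regular. As there are no nontrivial idempotents, every nonzero element is invertible, a contradiction.

**The condition on split objects is needed.** Let $p\ge5$. Take the Waldhausen categories of finitely generated modules over $\mathbb Z/p^2$ and over $\mathbb F_p[\epsilon]/(\epsilon^2)$, with monomorphisms as cofibrations and stable isomorphisms as weak equivalences. Both homotopy categories are the category of finite-dimensional $\mathbb F_p$-vector spaces, so every object is split.

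Consider the functor
$$M\longmapsto\ker(p\colon M\to M)/pM,$$
with $\epsilon$ acting as zero. It is additive and kills projectives, so it preserves weak equivalences. It induces an equivalence of homotopy categories. Nevertheless, the two K-theories differ by [Sc]. By Theorem A, they agree after inverting $p$.
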